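\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ds}{d_{\star}}
\newcommand{\tp}{\mathit{top}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{Connectivity Queries under Vertex Failures:\\ Linear in the Graph, Polynomial in the Failures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study oracles that preprocess an undirected graph $G$ with $n$ vertices and $m$ edges, receive a set $F$ of $d\le\ds$ failed vertices, and then answer connectivity queries in $G\setminus F$. The known solutions have preprocessing time that is superlinear in $n$ or exponential in $\ds$. We give a deterministic oracle that avoids both. It has preprocessing time $O(m)+\ds^{O(1)}n$, optimal space $O(\ds n)$, update time $d^{O(1)}$, and query time $O(d)$.

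This is a special case of an oracle for all small vertex cuts. After $O(m)+k^{O(1)}n$ preprocessing, and in $O(kn)$ space, it can be given \emph{any} vertex set $U$, and it returns a graph of size $k^{O(1)}|U|$ that has the same vertex cuts of size at most $k$ on $U$ as $G$. Apart from sorting $U$, this takes $k^{O(1)}|U|$ time. Both oracles rest on a new construction of unbreakable tree decompositions: we compute one with adhesion and unbreakability $k^{O(1)}$ in $O(m)+k^{O(1)}n$ time. The previous linear-time construction takes $O(m)+k^{O(k^2)}n$ time and, as far as we know, even polynomial time had not been achieved for vertex cuts.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph with $n$ vertices and $m$ edges, and let $\ds$ be a bound on the number of vertices that may fail together. A vertex-failure connectivity oracle works in three phases. It first preprocesses $G$. It is then updated with a set $F$ of $d\le\ds$ failed vertices. Finally, it decides for given pairs $x,y$ whether $G\setminus F$ has a path from $x$ to $y$. Its quality is measured by $(1)$ the preprocessing time, $(2)$ the number of words stored after the preprocessing, $(3)$ the update time, and $(4)$ the query time. Ideally, the first two are linear in the size of the graph, and the last two do not depend on it. We ask whether this is possible with a polynomial dependence on the number of failures.

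\subsection{Previous work}

The problem is well understood up to factors that grow slowly with $n$. Following Duan and Pettie~\cite{DP}, Long and Saranurak~\cite{LS} obtained bounds that are conditionally optimal up to $n^{o(1)}$ factors, and these factors have since become polylogarithmic~\cite{LW,BFSW}. Kosinas~\cite{K23} pointed out that such results leave open the case of few failures. He gave a DFS-based oracle that loses only one factor of $\log n$, and later an optimal oracle for three failures~\cite{K25}.

For general $\ds$, an update time independent of $n$ has been expensive. The randomized oracle of van den Brand and Saranurak~\cite{BS} needs quadratic space. The linear-space oracle of Pilipczuk et al.~\cite{PSSTV} is doubly exponential in $\ds$. Recently, Li et al.~\cite{LLPSW} obtained polynomial update time in near-linear space. Their preprocessing is exponential in $\ds$, and so is their space if queries must take $O(\ds)$ time.

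The last two oracles use \emph{unbreakable tree decompositions}~\cite{CLPPS}, a standard tool for parameterized cut problems. A \emph{separation} of $G$ is a pair $(A,B)$ with $A\cup B=V(G)$ and no edge between $A\setminus B$ and $B\setminus A$. Its \emph{separator} is $A\cap B$, its \emph{order} is $|A\cap B|$, and it is a \emph{$k$-cut} if its order is at most $k$. A set $X$ is \emph{$(q,k)$-unbreakable} if every $k$-cut has $|A\cap X|\le q$ or $|B\cap X|\le q$. One seeks a tree decomposition with small adhesion and unbreakable bags. Anand et al.~\cite{ALLLS} compute one in close-to-linear time for fixed $k$ (see also~\cite{ALLS}), and Korhonen~\cite{Kor} achieves optimal parameters in $k^{O(k^2)}n+O(m)$ time. A polynomial-time construction with parameters $k^{O(1)}$ is known for the weaker notion that considers only edge cuts~\cite{LSS}. We know of none for vertex cuts.

\subsection{Our contribution}

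\begin{theorem}\label{thm:oracle}
There is a deterministic vertex-failure connectivity oracle with preprocessing time $O(m)+\ds^{O(1)}n$, space $O(\ds n)$, update time $d^{O(1)}$, and query time $O(d)$.
\end{theorem}

\begin{table}[h]
\centering\small
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|c|}\hline
 & Preprocessing & Space & Update & Query\\ \hline\hline
Long and Saranurak~\cite{LS} & $m^{1+o(1)}+\tilde O(\ds m)$ & $O(m\log^*n)$ & $d^2n^{o(1)}$ & $O(d)$\\ \hline
Bhattacharya et al.~\cite{BFSW} & $O(\ds m\log^3n)$ & $O(m\log^3 n)$ & $\tilde O(d^2)$ & $O(d)$\\ \hline
Kosinas~\cite{K23} & $O(\ds m\log n)$ & $O(\ds m\log n)$ & $O(d^4\log n)$ & $O(d)$\\ \hline
Li et al.~\cite{LLPSW} & $\ds^{O(\ds^2)}n+\tilde O(m+\ds^6n)$ & $O(\ds^2n\alpha_c(n))$ & $O(\ds^4)$ & $O(\ds^3)$\\ \hline
Li et al.~\cite{LLPSW} & $\ds^{O(\ds^2)}n+\tilde O(m+\ds^6n)$ & $2^{O(\ds^2)}n+O(\ds^2n\alpha_c(n))$ & $O(\ds^6)$ & $O(\ds)$\\ \hline
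\textbf{This paper} & $O(m)+\ds^{O(1)}n$ & $O(\ds n)$ & $d^{O(1)}$ & $O(d)$\\ \hline
\end{tabular}
\caption{Deterministic oracles. $\tilde O$ hides factors polylogarithmic in $n$, and $\alpha_c$ is an inverse Ackermann function. After $O(m)$ time one may assume that $m=O(\ds n)$~\cite{NI}.}\label{table}
\end{table}

Table~\ref{table} compares this with earlier bounds. The space is optimal for $\ds\le n^{1-\epsilon}$.\footnote{Take the bipartite graphs with sides of size $n/2$ in which every left vertex has degree $\ds$. A left and a right vertex are adjacent exactly when no $\ds$ failures disconnect them. So the oracle determines the graph, and needs $\Omega(\ds n\log(n/\ds))$ bits. A counting bound of this kind appears in~\cite{DP}.} The query time is conditionally optimal up to subpolynomial factors~\cite{HKNS}. The unspecified exponents are large, and we make no claim of practicality. In particular, the oracles of~\cite{LS,BFSW} have faster updates when $d$ is large.

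Our data structure handles much more than connectivity. The \emph{trace} of a separation $(A,B)$ on a set $U$ is $(A\cap U,B\cap U)$. A graph $H$ with $U\subseteq V(H)$ \emph{$k$-mimics} $G$ on $U$ if, for every $j\le k$, the $j$-cuts of $H$ and the $j$-cuts of $G$ have the same set of traces on $U$.

\begin{theorem}\label{thm:cuts}
Given $G$ and $k$, we can deterministically build in $O(m)+k^{O(1)}n$ time a data structure of size $O(kn)$ with the following property. Given any $U\subseteq V(G)$, it returns a graph of size $k^{O(1)}|U|$ that $k$-mimics $G$ on $U$. This takes $k^{O(1)}|U|$ time, plus the time to sort $O(|U|)$ integers of value $O(n)$.
\end{theorem}

For example, with $U=F\cup\{x,y\}$ we learn in $k^{O(1)}$ time how many \emph{further} failures are needed to disconnect $x$ from $y$ in $G\setminus F$, if this number is at most $k-|F|$. Theorem~\ref{thm:cuts} is of interest even for a single set $U$: the almost-linear-time construction of mimicking networks for small vertex cuts in~\cite{SY} has an exponential dependence on $k$. The main step towards both theorems is the following.

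\begin{theorem}\label{thm:dec}
Given $G$ and $k\ge2$, we can deterministically compute in $O(m)+k^{O(1)}n$ time a tree decomposition of $G$ with adhesion $O(k^6)$, all of whose bags are $(O(k^9\log k),k)$-unbreakable in $G$.
\end{theorem}

If we allow time $n^{O(1)}$, with an exponent independent of $k$, we get adhesion $2k+1$ and $(3k^2,k)$-unbreakable bags (Lemma~\ref{lem:poly}). Section~\ref{sec:oracle} derives Theorems~\ref{thm:oracle} and~\ref{thm:cuts} from Theorem~\ref{thm:dec}, and Section~\ref{sec:dec} proves Theorem~\ref{thm:dec}.

\section{Preliminaries}

We work on a RAM with $\Theta(\log n)$-bit words, and we fix $k\ge2$. All algorithms are deterministic. Graphs are stored as simple graphs, and parallel edges are merged by radix sort when they arise. A rooted tree can be prepared in linear time for constant-time lowest common ancestor (LCA) and level-ancestor queries~\cite{HT,BF}.

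We write $N(C)$ for the set of neighbors of $C$ outside $C$, and $N[C]=C\cup N(C)$. A separation $(A,B)$ \emph{splits} a set that meets both $A\setminus B$ and $B\setminus A$. A set is \emph{$j$-inseparable} if no $j$-cut splits it. We abbreviate ``$(q,k)$-unbreakable in $G$'' to \emph{$q$-unbreakable}. Both properties pass to subsets and to supergraphs, and every $k$-inseparable set is $k$-unbreakable. We will often use the following observation.
\begin{equation}\tag{$*$}
\text{If $C$ is connected, meets $A$, and avoids $A\cap B$, then $C\subseteq A\setminus B$ and $N(C)\subseteq A$.}
\end{equation}

We rely on three known theorems. The second is Korhonen's construction of a $(k+1)$-lean tree decomposition. The third is the cut-covering lemma of Kratsch and Wahlstr\"om, which was derandomized by Koana and Kumabe.

\begin{theorem}[\cite{NI}]\label{thm:NI}
Given a graph and $j$, we can find in linear time a spanning subgraph that is a union of $j+1$ forests and has the same $j$-cuts. We call it a \emph{$j$-certificate}.
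\end{theorem}

\begin{theorem}[\cite{Kor}]\label{thm:Kor}
There is an integer $h=h(k)=O(k^2\log k)$ such that, for any graph with $n$ vertices and $m$ edges, we can compute in $O(2^hn+m)$ time a tree decomposition with adhesion at most $k$ and $(k,k)$-unbreakable bags.
\end{theorem}

\begin{theorem}[\cite{KW,KK}]\label{thm:KW}
Given a graph and a vertex set $T$, we can find in polynomial time a set $Z$ of $|T|^{O(1)}$ vertices such that, for all $T_1,T_2\subseteq T$, some minimum vertex set meeting all $T_1$--$T_2$ paths is contained in $Z$.
\end{theorem}

\subsection{Decomposition-based concepts}

Tree decompositions are rooted. For a node $t$, we let $\beta(t)$ be its bag, and $\sigma(t)$ its \emph{adhesion}, i.e., the intersection of $\beta(t)$ with the bag of the parent (empty for the root). The \emph{interior} $\alpha(t)$ is the union of the bags in the subtree of $t$, minus $\sigma(t)$. We let $\tp(v)$ be the highest node whose bag contains $v$. An \emph{$(a,q)$-decomposition} has adhesions of size at most $a$ and $q$-unbreakable bags.

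Two vertices that share no bag are separated by an adhesion that contains neither. So, by the Helly property of subtrees, if all adhesions have size at most $a$, then \emph{every $a$-inseparable set lies in a bag}. If a nonempty set lies in some bag, then it lies in the bag of the deepest $\tp(v)$ among its vertices $v$, which we can find by scanning the set.

A non-root node $t$ is \emph{tight} if $\alpha(t)$ is connected and $N(\alpha(t))=\sigma(t)$. A decomposition is \emph{compact} if its root bag is empty, and every other node $t$ is tight and has $\beta(t)\ne\sigma(t)$. It then has at most $n+1$ nodes.

\begin{lemma}\label{lem:compact}
A decomposition with adhesion at most $a$ can be made compact, so that every new bag is contained in an old bag and every new adhesion in an old adhesion. This takes $O(an+m)$ time after reading the input.
\end{lemma}
\begin{proof}
For every node $t$ and every component $D$ of $G[\alpha(t)]$ that meets $\beta(t)$, create a node with bag $N(D)\cup(D\cap\beta(t))$. Note that $N(D)\subseteq\sigma(t)$. The components of $D\setminus\beta(t)$ are again sets of this kind, and we make them the children of $D$. The components of $G$ are the children of an empty root. The node of $D$ has interior $D$ and adhesion $N(D)$, as required.

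We compute these nodes bottom-up. A finished set $D$ is represented by the list $N(D)$, and is handed to the deepest $\tp(v)$ with $v\in N(D)$. At a node $t$, one graph search over $\beta(t)\setminus\sigma(t)$, its incident edges, and the lists handed to $t$, gives the new sets and their neighborhoods.
\end{proof}

\begin{lemma}\label{lem:mark}
Let $\cT$ be a rooted tree with nonnegative node weights of total $W$, and let $\theta>0$. In linear time we can find an LCA-closed set $M$ that contains the root, such that $|M|\le1+2W/\theta$ and every component of $\cT\setminus M$ has weight less than $\theta$.
\end{lemma}
\begin{proof}
Going bottom-up, mark a node and discard its subtree whenever the remaining weight of that subtree reaches $\theta$. This marks at most $W/\theta$ nodes. Add their LCAs and the root.
\end{proof}

The removal of a set may leave very many components. The next lemma shows that few of them matter for small cuts.

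\begin{lemma}\label{lem:thin}
Let $\mathcal C$ be a family of components of $G\setminus X$, given by their neighborhoods, and let $j\ge2$. In $j^{O(1)}\sum_{C\in\mathcal C}(1+|N(C)|)$ time we can classify them as \emph{kept} or \emph{spare}, so that:
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item If $C$ is spare, then $N(C)$ is $j$-inseparable in the subgraph induced by $X$ and the kept components.
\item For every $Y\subseteq X$, at most $(j+1)^2|Y|$ kept components $C$ have $N(C)\subseteq Y$.
\item If $j=k$ and $X$ is $q$-unbreakable, then adding to $X$ at most $z$ vertices of each kept component gives a $(q+zk+z(k+1)^2q)$-unbreakable set.
\end{enumerate}
\end{lemma}
\begin{proof}
Every $C$ selects $\min\{j+1,|N(C)|\}$ of its neighbors, and proposes edges from each of them to all its other neighbors. These edges keep $N(C)$ connected after any $j$ vertex deletions. We perform $j+1$ rounds. In each round, we compute a $j$-certificate of the graph of edges proposed by the components not yet kept, and we keep one proposer of each certificate edge.

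For (1), let $|S|\le j$. In some round, no newly kept component meets $S$. Any two vertices of $N(C)\setminus S$ are joined by a path that avoids $S$ in the graph of that round, and hence in its certificate. Each edge of this path can be replaced by a path through its kept proposer. For (2), a kept component with $N(C)\subseteq Y$ accounts for a certificate edge inside $Y$, and the certificates consist of $(j+1)^2$ forests in total. For (3), take a $k$-cut with $|A\cap X|\le q$. By $(*)$, a kept component that meets $A$ either meets the separator or has its neighborhood in $A\cap X$. Now apply (2).
\end{proof}

\subsection{Flow-based concepts}

A graph $\Gamma'$ with $V(\Gamma')\subseteq V(\Gamma)$ is a \emph{reduction} of $\Gamma$ if every $k$-cut of $\Gamma'$ extends to a separation of $\Gamma$ with the same separator. This relation is transitive. For $T\subseteq V(\Gamma')$, we say that $\Gamma'$ \emph{preserves} a separation of $\Gamma$ on $T$ if $\Gamma'$ has a separation of no larger order with the same trace on $T$.

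\begin{lemma}\label{lem:cover}
Given $\Gamma$ and $T\subseteq V(\Gamma)$, we can compute, in time polynomial in $k$ and the size of $\Gamma$, a reduction with $(k|T|)^{O(1)}$ vertices that preserves every $k$-cut on $T$.
\end{lemma}
\begin{proof}
Replace every vertex of $T$ by $k+1$ copies, and apply Theorem~\ref{thm:KW} to the set of all copies. Let $Z$ consist of $T$ and the returned vertices that are not copies. Obtain $\Gamma'$ from $\Gamma[Z]$ by turning the neighborhood of every component of $\Gamma\setminus Z$ into a clique. No separation splits a clique, so $\Gamma'$ is a reduction.

Let $(A,B)$ be a $k$-cut of $\Gamma$ with separator $S$. Theorem~\ref{thm:KW} provides a minimum set $\hat S$ that separates the copies of $A\cap T$ from the copies of $B\cap T$. It contains all copies of $S\cap T$, and at most $|S\setminus T|\le k$ other vertices. Hence every vertex of $T\setminus S$ has a copy outside $\hat S$. Let $S'\subseteq Z$ consist of $S\cap T$ and the vertices of $\hat S$ that are not copies. A path in $\Gamma\setminus S'$ from $T\setminus B$ to $T\setminus A$ would lift to a path that avoids $\hat S$, so there is none. Thus $S'$ is the separator of a separation with the same trace on $T$ as $(A,B)$, and $|S'|\le|S|$. Its trace on $Z$ is a separation of $\Gamma'$.
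\end{proof}

Cuts with a small side can be handled without reading the whole graph. As in local flow algorithms (e.g.,~\cite{OZ}), we let every vertex absorb a small amount of flow.

\begin{lemma}\label{lem:local}
Let $\Gamma$ be stored with adjacency lists and degrees, let $T\subseteq V(\Gamma)$, and let $s\ge j\ge2$.
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item In $(s|T|)^{O(1)}$ time we can either list $A$ and $A\cap B$ for a $j$-cut with $T\subseteq A$ and $|A|<(j+1)(s+1)$, or conclude that no $j$-cut has $T\subseteq A$ and $|A|\le s$.
\item Let $j=k$. In $s^{O(1)}|T|$ time we can compute a reduction of size $s^{O(1)}|T|$ that preserves on $T$ every $k$-cut with a side of at most $s$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Call a vertex \emph{light} if its degree is less than $s$. We use a network with nodes $v^-,v^+$ for every vertex $v$, where $v^+$ is identified with the sink if $v$ is not light. There is an arc $v^-\to v^+$ of capacity $s+1$, and an arc of capacity $1$ from $v^-$ to the sink. If $v$ is light, there is an arc $v^+\to u^-$ of infinite capacity for every neighbor $u$. Let $\Lambda=(j+1)(s+1)$.

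If $(A,B)$ is a $j$-cut with $|A|\le s$, then all vertices of $A\setminus B$ are light. The set $[A,B]=\{v^-:v\in A\}\cup\{v^+:v\in A\setminus B\}$ has outgoing capacity $(s+1)|A\cap B|+|A|<\Lambda$. Conversely, let $\cX$ be a set of non-sink nodes with finite outgoing capacity. It defines a separation by $A=\{v:v^-\in\cX\}$ and $A\setminus B=\{v:v^-,v^+\in\cX\}$, and its outgoing capacity is again $(s+1)|A\cap B|+|A|$.

We will attach a source to nodes of $T$, and augment along shortest paths. Call $v$ \emph{full} if all arcs from $v^-$ to the sink are saturated. A search never has to continue past $v^-$, except to the sink, unless $v$ is full. When the flow value is $\varphi$, at most $\varphi$ vertices are full. So only $O(s(\varphi+|T|))$ arcs are ever examined.

(1) Join the source to $t^-$, for $t\in T$, with capacity $\Lambda$. If the flow value reaches $\Lambda$, then no $j$-cut has $T\subseteq A$ and $|A|\le s$. Otherwise, the nodes reachable in the final residual network define the required cut.

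(2) Join the source, with capacity $\Lambda$, to $t^-$ for all $t\in T$ and to $t^+$ for all light $t\in T$. Run $2s+1$ blocking-flow phases, so that no augmenting path with at most $2s+1$ arcs remains. The flow value is at most $2\Lambda|T|$, so this takes $s^{O(1)}|T|$ time. Let $Z$ consist of $T$ and the full vertices. A vertex of $Z$ is \emph{inner} if it is light and all its neighbors are in $Z$, and it is \emph{outer} otherwise. The graph $\Gamma'$ on $Z$ has all edges of $\Gamma$ at inner vertices. In addition, we join $k+1$ outer vertices (all, if there are fewer) to all other outer vertices. A $k$-cut of $\Gamma'$ has all outer vertices on one side, and we can add $V(\Gamma)\setminus Z$ to that side. So $\Gamma'$ is a reduction.

Let $(A,B)$ be a $k$-cut of $\Gamma$ with $|A|\le s$, and let $\cX=[A,B]$. Less than $\Lambda$ flow leaves $\cX$, so no source arc into $\cX$ is saturated. Let $\cY$ be the set of nodes of $\cX$ that have a residual path to the sink using only nodes of $\cX$. Since $|\cX|\le2s$, no node of a vertex of $T$ lies in $\cY$. The arcs from $\cX\setminus\cY$ to $\cY$ are saturated, and the arcs from $\cY$ to $\cX\setminus\cY$ carry no flow. By flow conservation on $\cY$, the capacity from $\cX\setminus\cY$ to $\cY$ is at most the capacity from $\cY$ to the outside of $\cX$. Thus the outgoing capacity of $\cX\setminus\cY$ is at most that of $\cX$.

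Therefore $\cX\setminus\cY$ defines a separation $(A',B')$ with $(s+1)|A'\cap B'|\le(s+1)|A\cap B|+s$, so its order is no larger. It has the same trace on $T$. All vertices of $A'$ are full, by the definition of $\cY$. Hence all vertices of $A'\setminus B'$ are inner, and $(A',B'\cap Z)$ is a separation of $\Gamma'$.
\end{proof}

\section{The algorithm for vertex failures}\label{sec:oracle}

\subsection{Initializing the data structure}\label{sec:init}

For Theorem~\ref{thm:cuts} we first replace $G$ with a $k$-certificate, so that $m=O(kn)$. We then compute the following.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item A compact $(a,q)$-decomposition with $k\le a\le q=k^{O(1)}$, prepared for LCA and level-ancestor queries. A leaf with at most $q$ vertices in its bag is called \emph{small}. We require that the number $\nu$ of non-root nodes that are not small leaves is $O(n/a^c)$, for a sufficiently large constant $c$.
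\item A \emph{local graph} for every node, and a \emph{link} for each of those $\nu$ nodes (Section~\ref{sec:pieces}).
\item A data structure for combining the links along a path (Section~\ref{sec:update}).
\end{enumerate}

For (i), apply Theorem~\ref{thm:dec} and Lemma~\ref{lem:compact}. Then apply Lemma~\ref{lem:mark} with the weights $|\beta(t)\setminus\sigma(t)|$ and $\theta=a^c$, and contract every component of unmarked nodes. The decomposition stays compact. The new bags have at most $a^c+a$ vertices, and we increase $q$ to this value if necessary. A new node is either a small leaf or the parent of a marked node, which gives the bound on $\nu$.

\subsection{The general idea}

As in~\cite{PSSTV,LLPSW}, a set $U$ singles out $O(|U|)$ nodes of the decomposition, which are joined by $O(|U|)$ paths. The part of $G$ along such a path meets the rest in two adhesions, so Lemma~\ref{lem:cover} can replace it with a small graph. A singled-out node may have a huge bag and many children. However, once its children are replaced with small graphs, every $k$-cut has a small side there, and Lemma~\ref{lem:local} extracts the relevant part locally.

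\subsection{The structure of the pieces}\label{sec:pieces}

In this subsection we are given an arbitrary compact $(a,q)$-decomposition with $k\le a\le q$. We do not use Theorem~\ref{thm:dec}.

Assign every edge $uv$ to the deeper of $\tp(u)$ and $\tp(v)$. At every node $t$, apply Lemma~\ref{lem:thin} with $j=k$ to $\beta(t)$ and the interiors of the children of $t$. This classifies the children as kept or spare. Let $E_t$ be a $k$-certificate of the union of the cliques on $\sigma(c)$, over the spare children $c$. We add $E_t$ to $G$ and assign its edges to $t$. By Lemma~\ref{lem:thin}(1), this does not change the $k$-cuts of $G$.

A connected set of nodes defines a \emph{piece} $P$: the graph formed by their bags and their assigned edges. A \emph{boundary} of $P$ is any set $T\subseteq V(P)$ that contains the adhesions of all tree edges leaving this set of nodes.

\begin{definition}
A \emph{substitute} for a piece $P$ with boundary $T$ is a reduction of $P$ that preserves on $T$ the trace on $V(P)$ of every $k$-cut of $G$.
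\end{definition}

A substitute remains one for any smaller boundary. A substitute for $G$ itself, with boundary $U$, $k$-mimics $G$ on $U$.

\begin{lemma}\label{lem:subst}
(1) If a piece is partitioned into pieces $P_i$ with boundaries $T_i$ and substitutes $H_i$, then $\bigcup H_i$ is a substitute for it with boundary $\bigcup T_i$.

(2) If $H$ is a substitute for $P$ with boundary $T$, then so is the result of applying Lemma~\ref{lem:cover} to $(H,T)$. If $V(H)$ is $s$-unbreakable, the same holds for Lemma~\ref{lem:local}(2).
\end{lemma}
\begin{proof}
Distinct pieces $P_i$ share only boundary vertices. Hence a separation can be changed or extended in each of them independently, as long as the traces on the boundaries stay the same. This gives (1).

For (2), take a $k$-cut of $G$ and the corresponding separation $(A',B')$ of $H$. Extend the latter to $P$, and complete it outside $P$ with the original cut. The result is again a $k$-cut of $G$, and $(A',B')$ is its trace on $V(H)$. So $(A',B')$ is a $k$-cut of $H$, and it has a side of at most $s$ vertices if $V(H)$ is $s$-unbreakable. It is therefore preserved on $T$.
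\end{proof}

We now compute, bottom-up, a substitute $\Sigma_t$ for the piece of the subtree of $t$, with boundary $\sigma(t)$. The \emph{local graph} $J_t$ consists of $\beta(t)$, the edges assigned to $t$, and the graphs $\Sigma_c$ of the kept children $c$. For a set $L$ of children, $J_t^L$ is defined in the same way, but without the graphs $\Sigma_c$ for $c\in L$.

The graph $J_t^L$ is a substitute, with boundary $\beta(t)$, for the subtree of $t$ minus the subtrees of $L$. For the kept children this is Lemma~\ref{lem:subst}(1). A spare child $c$ can be omitted, because $E_t$ prevents a $k$-cut from splitting $\sigma(c)$, and so $\alpha(c)$ can be added to one side.

If $t$ is a small leaf, we let $\Sigma_t=J_t$. Otherwise, we obtain $\Sigma_t$ from $J_t$ by applying Lemma~\ref{lem:local}(2) and then Lemma~\ref{lem:cover}, with $T=\sigma(t)$. In this case $\Sigma_t$ has size $a^{O(1)}$. The first application is valid because, by Lemma~\ref{lem:thin}(3), $V(J_t)$ is $s$-unbreakable for a fixed $s=q^{O(1)}$. For a child $c$ of $t$, the \emph{link} of $c$ is obtained in the same way from $J_t^{\{c\}}$, with $T=\sigma(t)\cup\sigma(c)$. It also has size $a^{O(1)}$.

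We store $J_t$ with doubly linked adjacency lists. Every edge has a counter of the graphs that contribute it, and every edge of $\Sigma_c$ points to its copy. Thus we can switch from $J_t$ to $J_t^L$, and back, in $q^{O(1)}|L|$ time. In total, the local graphs and the links are computed in $q^{O(1)}(n+m)$ time.

Now let $M$ be an LCA-closed set of nodes that contains the root, and let $U$ be a set of vertices with $\tp(u)\in M$ for all $u\in U$. A child of a node of $M$ is \emph{live} if its subtree meets $M$. We partition the tree into the following \emph{$M$-pieces}.
\begin{itemize}[itemsep=0pt]
\item For $t\in M$, let $L$ be its set of live children, and take the subtree of $t$ minus the subtrees of $L$. Its boundary is $T_t=\sigma(t)\cup\bigcup_{c\in L}\sigma(c)\cup\{u\in U:\tp(u)=t\}$. We get a substitute by applying Lemma~\ref{lem:local}(2) to $(J_t^L,T_t)$.
\item A live child $c_0\notin M$ has a unique highest descendant $c_r$ in $M$. Let $c_0,\dots,c_r$ be the path to it. The subtree of $c_0$ minus the subtree of $c_r$ is a \emph{segment}, with boundary $\sigma(c_0)\cup\sigma(c_r)$. We get a substitute of size $a^{O(1)}$ by multiplying the links of $c_1,\dots,c_r$, with any bracketing. Here the \emph{product} of two consecutive substitutes is their union, reduced by Lemma~\ref{lem:cover} with respect to the two outer adhesions.
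\end{itemize}
Let $H(M,U)$ be the union of these substitutes. There are $|M|-1$ live children, so $\sum_t|T_t|\le|U|+2a(|M|-1)$. With Lemma~\ref{lem:subst}, we have shown the following.

\begin{proposition}\label{prop:assemble}
$H(M,U)$ is a substitute for $G$ with boundary $\bigcup_{t\in M}T_t\supseteq U$, and its size is $q^{O(1)}(|M|-1+|U|)$. Given $M$ in preorder, it is built in $q^{O(1)}(|M|+|U|)$ time, plus the time to multiply the links of the segments.
\end{proposition}

\subsection{Handling the updates: construction of a mimicking graph}\label{sec:update}

The names of the non-boundary vertices are irrelevant for Theorem~\ref{thm:cuts}. So a link, or a product of links, can be encoded in $\ell=a^{O(1)}$ bits, as a graph with two ordered lists of boundary vertices. We combine tabulation with a standard method for path products (cf.~\cite{Cha}).

\begin{lemma}\label{lem:path}
Let a rooted forest have $\nu\le n$ nodes with $\ell$-bit labels, and suppose that the product of two labels is a label computable in $\ell^{O(1)}$ time. With $\ell^{O(1)}\nu+O(n)$ preprocessing time and space, we can return in $\ell^{O(1)}$ time the product, under some bracketing, of the labels on any path from a node to an ancestor.
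\end{lemma}
\begin{proof}
If $\log n\le\ell^4$, store the products of all such paths whose number of nodes is a power of two.

Otherwise, let $g=\lfloor\sqrt{\log n}\rfloor$. Tabulate the products of all sequences of at most $g$ labels; there are $n^{o(1)}$ of them. Every node stores, in one word, its own label and those of its $g-1$ nearest ancestors. So a path of at most $g$ nodes needs one lookup. Choose a residue class of depths modulo $g$ that contains at most $\nu/g$ nodes. These nodes form a new forest, in which the parent of a node is its $g$-th ancestor, and its label is the product of its word. By level-ancestor queries, any path splits into two short paths and a path of the new forest.

After doing this twice, $O(\nu/\log n)$ nodes remain. Take a centroid decomposition of the last forest. For every centroid, store the products of the paths between it and its ancestors and descendants in its component. This needs $O(\nu)$ products. An LCA query in the centroid tree then gives any path as at most three stored factors.
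\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}]
We apply Lemma~\ref{lem:path} to the $\nu$ nodes of Section~\ref{sec:init}, labeled with their links. The preprocessing takes $O(m)+k^{O(1)}n$ time.

Given $U$, take the root, the nodes $\tp(u)$ for $u\in U$, and their parents. Sort them in preorder, add the LCAs of consecutive nodes, and sort again. This gives an LCA-closed set $M$ of size $O(|U|)$. A small leaf in $M$ has its parent in $M$, so every link of a segment is available. By Proposition~\ref{prop:assemble} and Lemma~\ref{lem:path}, we can return $H(M,U)$ within the stated time.

It remains to bound the space. The links, the structure of Lemma~\ref{lem:path}, and the graphs $\Sigma_c$ of the $\nu$ nodes take $a^{O(1)}\nu+O(n)$ words. This exponent does not depend on the constant $c$ of Section~\ref{sec:init}, so we can make the total $O(n)$. The bags of these nodes have total size at most $n+a\nu=O(n)$, and hence the sets $E_t$ have $O(kn)$ edges. A small leaf is tight, so each vertex of its adhesion is incident with an edge assigned to it. Thus the small leaves and the original edges take $O(n+m)=O(kn)$ words.
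\end{proof}

\subsection{Answering the queries}

To reach query time $O(d)$, we use the query algorithm of Kosinas~\cite[Section 3.5]{K23}, which we recall in the proof.

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Replace $G$ with a $2\ds$-certificate. Build the structure of Theorem~\ref{thm:cuts} for $k=2,4,8,\dots$, up to the first value that is at least $\ds$. The sizes sum to $O(\ds n)$. Store also a DFS forest, with a level-ancestor structure. For every vertex $v$, store in sorted order the $\ds+1$ proper ancestors of $v$ closest to the root that receive a back-edge from the subtree of $v$ (or all of them, if there are fewer). These are the low points of~\cite[Corollary 2.2]{K23}, and they are computed in $O(m+\ds n\log(\ds+1))$ time.

Let $F$ be given. A component of the DFS forest minus $F$ is \emph{internal} if its root has a failed descendant. Each internal component contains the parent of a failed vertex, so there are at most $d$ of them. For any $x\notin F$ we can find the root of its component in $O(d)$ time, from the nearest failed ancestor of $x$ and one level-ancestor query. In the update, we sort $F$, let $U$ consist of $F$ and the roots of the internal components, and compute a graph $H$ that $k$-mimics $G$ on $U$, for the least available $k\ge d$. Two roots are disconnected in $G\setminus F$ if and only if they are split by a $d$-cut whose separator contains $F$. This is a property of traces on $U$. So we label the roots with their components in $H\setminus F$. The update takes $d^{O(1)}$ time.

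For a query vertex $x$, find the root $\rho$ of its component. If this is internal, we use its label. Otherwise it is the entire subtree of $\rho$, and the parent of $\rho$, if any, has failed. All its surviving neighbors are proper ancestors of $\rho$, and they lie in internal components. Merge the first $d+1$ low points of $\rho$ with $F$. If one of them survives, we use its label. If none does, the subtree is a component of $G\setminus F$, and we use $\rho$ as a new label. Two vertices are connected exactly when their labels agree, and this takes $O(d)$ time.
\end{proof}

\section{The algorithm for the decomposition}\label{sec:dec}

\subsection{The general idea}

With $h$ as in Theorem~\ref{thm:Kor}, let
\[
p=129k^2,\qquad K=k+(k+1)p,\qquad q_1=3K^2,\qquad q_\star=q_1(1+k(h+1)).
\]
Thus $q_1=O(k^6)$ and $q_\star=O(k^9\log k)$. Most of this section proves the following.

\begin{proposition}\label{prop:improve}
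Given a compact $(w,w)$-decomposition $\cD$ of $G$ with $w\ge k$, we can compute a $(2q_1,q_\star)$-decomposition of $G$ in $w^{O(1)}(n+m)$ time.
\end{proposition}

The output parameters do not depend on $w$. So the proposition can repair the loss at every level of a recursion on smaller graphs, which gives Theorem~\ref{thm:dec} (Section~\ref{sec:rec}).

The proof has three steps. First, we use $\cD$ to build a substitute for $G$ with $w^{O(1)}n/2^h$ vertices, on which we can afford Theorem~\ref{thm:Kor}. (Shrinking a graph in order to pay for an exponential-time algorithm is also used in~\cite{KLS}.) This gives a \emph{skeleton} with adhesion $k$, below which the rest of $G$ fits in $h+1$ levels. Second, we build those levels so that their adhesions, although large, are $p$-unbreakable. Third, this allows us to refine every bag separately into $q_1$-unbreakable bags. We then contract the tree edges with large adhesions. Since they lie on only $h+1$ levels, the contraction costs a factor of $O(kh)$.

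\subsection{The skeleton}

Apply Lemma~\ref{lem:mark} to the tree of $\cD$, with unit weights and $\theta=2^h$, and let $M$ be the result. Compute $H=H(M,\emptyset)$, multiplying the links one by one and retaining the names of the vertices. This takes $w^{O(1)}(n+m)$ time. The edges $E_t$ are not needed afterwards. Let
\[
U=\bigcup_{t\in M}T_t,\qquad Z=V(H),\qquad Z^+=Z\cup\bigcup_{t\in M}\beta(t).
\]
By Proposition~\ref{prop:assemble}, $H$ is a substitute for $G$ with boundary $U$, and $|Z|\le w^{O(1)}n/2^h$. (If $M$ consists of the root alone, $H$ is empty.)

\begin{lemma}\label{lem:spread}
There is a number $b=w^{O(1)}$, with $b\ge\max\{w,5k^2\}$, such that:
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item If $D$ is connected and avoids $U$, then $N[D]\cap Z^+$ is $b$-unbreakable.
\item Every component of $G\setminus Z^+$ has at most $b$ neighbors, and meets fewer than $2^h$ bags of $\cD$.
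\end{enumerate}
\end{lemma}
\begin{proof}
(1) $U$ contains the boundaries of all $M$-pieces, so $N[D]$ lies in one of them. In the piece of $t\in M$, the vertices of $Z^+$ belong to $V(J_t)$, which is $w^{O(1)}$-unbreakable. In a segment they belong to its substitute, which has size $w^{O(1)}$.

(2) Such a component avoids the bags of $M$, so it meets only bags of one component of unmarked nodes. This is a segment, or the subtree of a non-live child $c$ of a node of $M$. The vertices of $Z^+$ there belong to the substitute of the segment, or to $\Sigma_c$, respectively.
\end{proof}

Apply Theorem~\ref{thm:Kor} to $H$. By the bound on $|Z|$, this takes $w^{O(1)}(n+m)$ time. Every $k$-cut of $H$ extends to $G$ with the same separator. Therefore the two ends of an edge of $G[Z]$ are $k$-inseparable in $H$, and so is the neighborhood of a component of $G\setminus Z$. Each of these sets thus lies in a bag. We add every component of $G\setminus Z$ to one bag that contains its neighborhood, and we apply Lemma~\ref{lem:compact}. The result is a compact decomposition $\cD'$ of $G$. Its adhesions have size at most $k$ and lie in $Z$, and the intersection of each bag with $Z$ is $(k,k)$-unbreakable in $H$.

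In the rest of this subsection, $\alpha,\beta,\sigma$ refer to $\cD'$. The \emph{skeleton} is the subtree formed by the root and the nodes $x$ with $\alpha(x)\cap U\ne\emptyset$. For a skeleton node $x$, let $Y_x$ be the union of $U\cap\beta(x)$, $\sigma(x)$, and the adhesions of the children of $x$ in the skeleton.

\begin{lemma}\label{lem:Y}
$Y_x$ is $5k^2$-unbreakable in $G$.
\end{lemma}
\begin{proof}
Let $(A,B)$ be a $k$-cut of $G$ with separator $S$. There is a $k$-cut of $H$ with the same trace on $U$. Extend it to a $k$-cut $(A',B')$ of $G$, with separator $S'$. By symmetry, we may assume that $I=A'\cap\beta(x)\cap Z$ has at most $k$ vertices. Note that $A\cap U\cap\beta(x)\subseteq I$.

Let $c$ be a skeleton child of $x$ such that $\alpha(c)$ avoids $S\cup S'$, and let $y\in\sigma(c)\cap(A\setminus B)$. Since $y$ has a neighbor in $\alpha(c)$, $(*)$ gives $\alpha(c)\subseteq A$. Since $\alpha(c)$ contains a vertex of $U$, it meets $A'$. Then $(*)$ gives $\sigma(c)\subseteq A'$, and so $y\in I$. Hence $A\cap Y_x$ is covered by $I$, $S$, $\sigma(x)$, and the adhesions of at most $2k$ children. Its size is at most $3k+2k^2$.
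\end{proof}

Let $W=\bigcup_xY_x$, so that $U\subseteq W\subseteq Z$. Merge every node outside the skeleton into its nearest skeleton ancestor. The merged bag of $x$ meets $W$ exactly in $Y_x$. A component $D$ of $G\setminus W$ avoids all remaining adhesions. So it lies in the merged bag of a single node $x$, and $N(D)\subseteq Y_x$. Call $D$ \emph{wide} if $|N(D)|>2b$. Let $X_x$ be the union of $Y_x$ and the sets $D\cap Z^+$, over the wide components $D$ at $x$. The \emph{regions} of $x$ are the components of its merged bag minus $X_x$. They are components of $G\setminus X_x$, and they avoid $U$.

\begin{lemma}\label{lem:X}
$X_x$ is $(k+1)b$-unbreakable, and every region of $x$ has at most $2b$ neighbors.
\end{lemma}
\begin{proof}
Take a $k$-cut $(A,B)$. By Lemma~\ref{lem:Y} we may assume that $|A\cap Y_x|\le b$. Let $D$ be a wide component at $x$. More than $b$ vertices of $N(D)\subseteq Z^+$ lie outside $A$. So Lemma~\ref{lem:spread}(1) gives $|A\cap D\cap Z^+|\le b$, and by $(*)$, $D$ can meet $A$ only if it meets the separator. Thus $|A\cap X_x|\le b+kb$. A region is either a component of $G\setminus W$ that is not wide, or a component of $G\setminus Z^+$. In the second case we use Lemma~\ref{lem:spread}(2).
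\end{proof}

\subsection{Making the adhesions unbreakable}

We cannot afford to test all bipartitions of a large adhesion. The next lemma uses only a linear number of flow problems per test.

\begin{lemma}\label{lem:split}
Let $C$ be a connected set with $|N(C)|\le r$. We can find a set $S_C\subseteq C$ of at most $r^2$ vertices such that, for every component $C'$ of $C\setminus S_C$, the set $N(C')$ is $p$-unbreakable and $|N(C')|\le|N(C)|$. The time is $r^{O(1)}$ per edge with an end in $C$.
\end{lemma}
\begin{proof}
We first give a test for a subgraph $\Gamma$ of $G$ and a set $R$ of $\rho\ge1$ of its vertices. The test either shows that $R$ is $p$-unbreakable, or finds a separation $(A,B)$ of $\Gamma$, with separator $S$, such that
\begin{equation}\label{eq:sparse}
4|S|<\min\{|A\cap R|,|B\cap R|\}.
\end{equation}
Identify $R$ with a subset of $\{0,1\}^i$, where $2^i<2\rho$. For $y\in\{0,1\}^i$, let $\chi_y(x)=(-1)^{\langle x,y\rangle}$. Let $f_y$ be the function on $R$ obtained from $\chi_y$ by subtracting its mean over $R$. Then $|f_y|\le2$, and its positive and negative parts $f_y^+,f_y^-$ have the same sum $\Delta$. For a vertex set $X$, we write $f(X)$ for the sum of $f$ over $X\cap R$.

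For each $y$ we try to route the supplies $f_y^+$ to the demands $f_y^-$ in $\Gamma$, with capacity $8$ on every vertex (including the ends of the paths). After scaling by $\rho$, this needs $O(\rho^2)$ augmentations. By the max-flow min-cut theorem, it succeeds if and only if every separation satisfies
\begin{equation}\label{eq:flow}
8|S|+f_y^+(B\setminus A)+f_y^-(A\setminus B)\ge\Delta .
\end{equation}
If it fails, we obtain a separation with $8|S|<f_y^+(A)\le2|A\cap R|$ and $8|S|<f_y^-(B)\le2|B\cap R|$. This is~\eqref{eq:sparse}.

Suppose that it succeeds for all $y$, and let $(A,B)$ be a $k$-cut of $\Gamma$. Applying~\eqref{eq:flow} to $(A,B)$ and to $(B,A)$ gives $|f_y(A)|\le8k$. Let $g$ be equal to $\mathbf 1_A-|A\cap R|/\rho$ on $R$, and to zero on the rest of $\{0,1\}^i$. Then $f_y(A)=\sum_xg(x)\chi_y(x)$. By the orthogonality of the functions $\chi_y$,
\[
64k^2\ \ge\ 2^{-i}\sum_yf_y(A)^2\ =\ \sum_xg(x)^2\ =\ \frac{|A\cap R|\,|R\setminus A|}{\rho}\ \ge\ \frac12\min\{|A\cap R|,|R\setminus A|\}.
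\]
Since $|B\cap R|\le|R\setminus A|+k$, the set $R$ is $p$-unbreakable.

Now start with the graph $\Gamma$ of the edges that have an end in $C$, and with $R=N(C)$. (If $R=\emptyset$, there is nothing to do.) Whenever the test finds a separation, replace $(\Gamma,R)$ with $(\Gamma[A],(R\cap A)\cup S)$ and $(\Gamma[B],(R\cap B)\cup S)$. Let $\rho_1\le\rho_2$ be the sizes of the two new sets. We have $\rho_1+\rho_2\le\rho+2|S|$ and $4|S|<\rho_1$. Hence $\rho>\rho_2+\rho_1/2$, and so $\rho^2>\rho_1^2+\rho_2^2$. Thus the sets never grow, there are at most $r^2$ replacements, and the final sets have total size at most $r^2$. Let $S_C$ be the set of vertices of $C$ that lie in a final set. A component $C'$ of $C\setminus S_C$ avoids all separators that were used. So it passes, with all its incident edges, to one final pair $(\Gamma,R)$, and $N(C')\subseteq R$.
\end{proof}

We now extend the skeleton downwards. A node waiting to be processed has a provisional bag $X$ and a family of regions, which are components of $G\setminus X$. For a skeleton node $x$, the provisional bag is $X_x$. We process a node as follows.
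\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item Apply Lemma~\ref{lem:thin} with $j=k$ to its regions. For every kept region $C$, add $S_C$ to the bag, and replace $C$ with the components of $C\setminus S_C$.
\item For every resulting region $C$, choose a nonempty \emph{block} $C^*\subseteq C$. If $C$ meets $Z^+$, let $C^*=C\cap Z^+$. Otherwise, let $\cT_C$ be the subtree of nodes of $\cD$ whose bags meet $C$, and let $C^*$ be the intersection of $C$ with the bag of a centroid of $\cT_C$.
\item For every such $C$, create a child with provisional bag $N(C)\cup C^*$. Its regions are the components of $C\setminus C^*$.
\end{enumerate}

\begin{proposition}\label{prop:shallow}
This procedure computes in $w^{O(1)}(n+m)$ time a $(w^{O(1)},w^{O(1)})$-decomposition $\cD_1$ of $G$. All its non-root nodes are tight, and all its adhesions are $p$-unbreakable. Every path from the root to a leaf has at most $h+1$ adhesions of size greater than $k$.
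\end{proposition}
\begin{proof}
The child created for $C$ has interior $C$ and adhesion $N(C)$. This adhesion is $p$-unbreakable, by Lemma~\ref{lem:split} or by Lemma~\ref{lem:thin}(1). The skeleton nodes have the same interiors and adhesions as in $\cD'$. So all non-root nodes are tight.

Consider the generations of new nodes below the skeleton. From the second generation on, the interiors $C$ avoid $Z^+$, and so $|\cT_C|<2^h$ by Lemma~\ref{lem:spread}(2). Each further generation at least halves $|\cT_C|$. Hence there are at most $h+1$ generations.

A component $C'$ of $C\setminus C^*$ has at most $b$ neighbors in $C^*$. If $C^*=C\cap Z^+$, this follows from Lemma~\ref{lem:spread}(2). Otherwise $C'$ avoids the centroid bag, so its neighbors in that bag lie in one adhesion of $\cD$. Step (1) does not enlarge neighborhoods. Therefore all regions have at most $r=(h+2)b$ neighbors.

Every block is $b$-unbreakable, by Lemma~\ref{lem:spread}(1) or because it lies in a bag of $\cD$. With Lemma~\ref{lem:X}, this shows that all provisional bags are $w^{O(1)}$-unbreakable. By Lemma~\ref{lem:thin}(3), with $z=r^2$, so are the final bags. The regions of one generation are disjoint, and we find $\cT_C$ by listing the bags of each vertex of $C$. So a generation takes $w^{O(1)}(n+m)$ time.
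\end{proof}

\subsection{Making the bags unbreakable}

The next three lemmas hold for any graph $\Gamma$ and any integer $K\ge2$. A set $X\subseteq V(\Gamma)$ is \emph{good} if every component of $\Gamma\setminus X$ has at most $K$ neighbors. For $v\in X$, let $D_v$ consist of $v$ and the components of $\Gamma\setminus X$ adjacent to it. Then $D_v$ is connected and $N(D_v)\subseteq X$.

We start with $X=V(\Gamma)$ and shrink it. Part (2) below is the \emph{carving} operation of~\cite{ALLLS}, which is in the spirit of the exchange argument for lean decompositions~\cite{BD}. Part (1) lets us find a cut to carve along without any exponential search.

\begin{lemma}\label{lem:carve}
Let $X$ be good, and let $(A,B)$ be a $K$-cut with separator $S$.
\begin{enumerate}[label=(\arabic*),itemsep=0pt]
\item If $|A\cap X|>K^2$, then $N[D_v]\subseteq A$ for some $v\in X$.
\item If $|A\cap X|>|S|$, then in $|A|^{O(1)}$ time we can find $S'\subseteq A$, with $|S'|\le|S|$, such that $X'=(X\setminus A)\cup S'$ is good. We have $|X'|<|X|$, and every component of $\Gamma\setminus X'$ lies in $A\setminus B$ or in a component of $\Gamma\setminus X$.
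\end{enumerate}
\end{lemma}
\begin{proof}
(1) A vertex of $S$ belongs to at most $K$ of the sets $D_v$. So $D_v$ avoids $S$ for some $v\in A\cap X$, and $(*)$ applies.

(2) Compute in $\Gamma[A]$ a minimum set $S'$ that meets all paths from $A\cap X$ to $S$. (The edges inside $S$ can be ignored.) It is the separator of a separation $(A',B')$ of $\Gamma$ with $A\cap X\subseteq A'\subseteq A$ and $B\subseteq B'$. By Menger's theorem, there are $|S'|$ disjoint paths inside $A'$ from $S'$ to $A\cap X$.

A component of $\Gamma\setminus X'$ in $A'\setminus B'\subseteq A\setminus B$ has all its neighbors in $S'$. A component $D'$ in $B'\setminus A'$ avoids $X$, so it lies in a component $D$ of $\Gamma\setminus X$. Then $N(D')\subseteq(N(D)\cap B')\cup(S'\cap D)$. The path that starts at a vertex of $S'\cap D$ must leave $D$, and it does so at a vertex of $N(D)\setminus B'$. These vertices are distinct. Hence $|N(D')|\le|N(D)|\le K$.
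\end{proof}

\begin{lemma}\label{lem:poly}
Let $C$ be a connected set of $\Gamma$ with $|N(C)|\le2K+1$. In $|N[C]|^{O(1)}$ time we can compute a tree decomposition of $\Gamma[N[C]]$ with adhesion at most $2K+1$, whose root bag contains $N(C)$, and whose bags are $(3K^2,K)$-unbreakable in $\Gamma$.
\end{lemma}
\begin{proof}
We work in the graph $\Gamma_C$ on $N[C]$ of the edges with an end in $C$. Let $R$ consist of $N(C)$ and one vertex of $C$. Call a set \emph{balanced} if it contains at most half of $R$. We maintain a good set $X$ such that all components of $\Gamma_C\setminus X$ are balanced. We start with $X=N[C]$, and repeat the following.

Suppose first that some $v\in X$ has $|N(D_v)|\le K$. If $D_v$ is balanced, we carve along $(N[D_v],V(\Gamma_C)\setminus D_v)$. Otherwise we replace $X$ with $\{v\}\cup N(D_v)$ and stop. The invariant still holds: the components inside $D_v$ are unchanged, and the others avoid $D_v$ and have their neighbors in $N(D_v)$. The new set has at most $K+1\le K^2$ vertices.

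Suppose now that there is no such $v$. For each $v\in X$, choose a set $Z_v$ of $K+1$ vertices of $N(D_v)$. For every pair $u,v$, use a maximum flow to look for a $K$-cut with $Z_u\subseteq A$ and $Z_v\subseteq B$. If we find one, we name its sides so that $A\setminus B$ is balanced, and we carve along it. Otherwise we stop, and $X$ is $(K^2,K)$-unbreakable by Lemma~\ref{lem:carve}(1).

Every carving shrinks $X$, so this takes polynomial time. The root bag is $X\cup R$. It is $(K^2+2K+2,K)$-unbreakable, and $K^2+2K+2\le3K^2$. A component of $C\setminus(X\cup R)$ lies in a component of $\Gamma_C\setminus X$, so it has at most $K+|R|/2\le2K+1$ neighbors. We recurse on these components. Each call removes a vertex of $C$, so there are at most $|C|$ calls.
\end{proof}

\begin{lemma}\label{lem:refine}
Let $Q\ge K$. In $Q^{O(1)}(|V(\Gamma)|+|E(\Gamma)|)$ time we can compute a tree decomposition of $\Gamma$ with adhesion at most $2K+1$, such that $\min\{|A\cap X|,|B\cap X|\}\le3K^2$ for every bag $X$ and every $K$-cut with $|A|\le Q$.
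\end{lemma}
\begin{proof}
We maintain a good set $X$, initially $V(\Gamma)$, such that all components of $\Gamma\setminus X$ have fewer than $Q'=(K+1)(Q+1)$ vertices. Call $v\in X$ \emph{settled} if no $K$-cut has $N[D_v]\subseteq A$ and $|A|\le Q$. We keep a queue that contains all unsettled vertices; initially it contains all vertices. A vertex $v$ taken from the queue is skipped if it has left $X$. Otherwise we explore $N[D_v]$, and act as follows.
\begin{itemize}[itemsep=0pt]
\item If we see more than $Q$ vertices, we stop exploring, because $v$ is settled.
\item Otherwise, if $|N(D_v)|\le K$, we carve along $(N[D_v],V(\Gamma)\setminus D_v)$.
\item Otherwise, we apply Lemma~\ref{lem:local}(1) to $K+1$ vertices of $N(D_v)$, with $j=K$ and $s=Q$. Either we learn that $v$ is settled, or we get a $K$-cut with $|A\cap X|>K$ and $|A|<Q'$, and we carve along it.
\end{itemize}
After a carving we enqueue $v$, the vertices of $S'$, and the neighbors of the old components that meet $S'$. These are $O(K^2)$ vertices, and we find them by exploring those components. For any other $u\in X'$, the old set $D_u$ avoids $S'$. So $D_u$ can only grow, and $u$ remains settled if it was. There are at most $|V(\Gamma)|$ carvings, and every step takes $Q^{O(1)}$ time.

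At the end all vertices of $X$ are settled. By Lemma~\ref{lem:carve}(1), every $K$-cut with $|A|\le Q$ has $|A\cap X|\le K^2$. We make $X$ the root bag, and attach to it the decompositions that Lemma~\ref{lem:poly} gives for the components of $\Gamma\setminus X$. Each takes $Q^{O(1)}$ time.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:improve}]
Compute the decomposition $\cD_1$ of Proposition~\ref{prop:shallow}, and let its bags be $Q_0$-unbreakable, where $Q_0=w^{O(1)}$. For a node $t$ of $\cD_1$, obtain $\Gamma_t$ from $G[\beta(t)]$ by turning $\sigma(t)$ and the adhesion of every child into a clique. These graphs have total size $w^{O(1)}(n+m)$. Apply Lemma~\ref{lem:refine} to each of them, with $Q=Q_0+K$. Root the decomposition of $\Gamma_t$ at a bag that contains the clique $\sigma(t)$, and attach it to a bag containing $\sigma(t)$ in the decomposition made for the parent of $t$. This gives a decomposition $\cD_2$ of $G$. The tree edges of $\cD_1$ survive in it, with the same adhesions and interiors. All other adhesions have size at most $2K+1$.

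We claim that the bags of $\cD_2$ are $q_1$-unbreakable. Let $(A,B)$ be a $k$-cut of $G$, and let $t$ be a node of $\cD_1$ with, say, $|A\cap\beta(t)|\le Q_0$. If the cut splits the adhesion of a child $c$, then its separator meets $\alpha(c)$, because $c$ is tight. So it splits at most $k+1$ of the cliques added to $\Gamma_t$. Each of them has at most $p$ vertices on one of the two sides. Take the trace of $(A,B)$ on $\beta(t)$, and add those vertices to both sides. We get a $K$-cut of $\Gamma_t$ whose first side has at most $Q$ vertices. Its sides contain $A\cap\beta(t)$ and $B\cap\beta(t)$, so the claim follows from Lemma~\ref{lem:refine}.

Finally, contract every tree edge of $\cD_2$ whose adhesion has more than $2q_1$ vertices. These are edges of $\cD_1$. So their lower ends are tight, and every path from the root to a leaf contains at most $h+1$ of them. Consider a set of nodes that are contracted into one, and let $t_0$ be the highest. Take a $k$-cut with, say, $|A\cap\beta(t_0)|\le q_1$. Adjacent bags of the set share more than $2q_1$ vertices. So if one has at most $q_1$ vertices in $A$, the other has more than $q_1$ in $B$, and hence at most $q_1$ in $A$. Thus all bags of the set have at most $q_1$ vertices in $A$.

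Let $c\ne t_0$ be a node of the set such that $\beta(c)\setminus\sigma(c)$ meets $A$. Since $\sigma(c)\not\subseteq A$, $(*)$ shows that $\alpha(c)$ meets the separator. A vertex lies in $\alpha(c)$ for at most $h+1$ such nodes $c$. Hence the merged bag has at most $q_1+k(h+1)q_1=q_\star$ vertices in $A$.
\end{proof}

\subsection{The recursion}\label{sec:rec}

We follow the matching recursion of Bodlaender~\cite{Bod}, which Korhonen~\cite{Kor} adapted to unbreakable decompositions.

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
We compute a $(2q_1,q_\star)$-decomposition; note that $2q_1\le q_\star$. If $n\le q_\star$, one bag suffices. Otherwise, replace $G$ with a $q_\star$-certificate. The ends of a deleted edge are $q_\star$-inseparable in the certificate, so they will share a bag. Thus a solution for the certificate is one for $G$. Compute a maximal matching, and let $\lambda=4(1+(q_\star+1)^2)$.

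Suppose that the matching has at least $n/\lambda$ edges. Contract them, recurse, and undo the contractions in all bags. The image of a $k$-cut of $G$ is a $k$-cut of the contracted graph, because no matching edge is split. So we obtain a $(2q_\star,2q_\star)$-decomposition of $G$.

Otherwise, the set $X$ of matched vertices has size less than $2n/\lambda$, and the components of $G\setminus X$ are single vertices. Apply Lemma~\ref{lem:thin} to them with $j=q_\star$. The subgraph induced by $X$ and the kept vertices has fewer than $n/2$ vertices, and we recurse on it. For every spare vertex $v$, the set $N(v)$ is $q_\star$-inseparable in this subgraph, so it lies in a bag. If $v$ has degree at most $q_\star$, we attach a leaf with bag $N[v]$ there. Otherwise we add $v$ to that bag. Suppose that a $k$-cut has at most $q_\star$ old vertices of a bag in $A$. A vertex added to this bag has a neighbor outside $A$, so it lies in $A$ only if it lies in the separator. Hence we again have a $(2q_\star,2q_\star)$-decomposition of $G$.

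In both cases we finish with Lemma~\ref{lem:compact} and Proposition~\ref{prop:improve}, for $w=2q_\star$. Apart from the first certificate, a level of the recursion with $n'$ vertices takes $k^{O(1)}n'$ time, and it makes one call on at most $(1-1/\lambda)n'$ vertices. The total time is $O(m)+k^{O(1)}\lambda n=O(m)+k^{O(1)}n$.
\end{proof}

\end{document}
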